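# Hadamard surfaces in flat and anti de Sitter 3-dimensional gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Weyl problem for complete surfaces in Minkowski 3-space, and obtain:

(a) *A realization theorem*: every complete CAT(0) metric on the plane is induced on a convex spacelike surface. A smooth metric of negative curvature is realized smoothly, whatever the behaviour of its curvature at infinity.

(b) *A classification*: for a visibility metric, the realizations with surjective Gauss map correspond bijectively, up to translation, to the orientation preserving homeomorphisms from the ideal boundary onto $\partial\mathbb H^2$. No regularity is assumed.

For smooth metrics of curvature $<-1$, the same homeomorphisms encode convex embeddings in anti de Sitter space. Uniqueness comes from comparing two embeddings by means of a surface in the static anti de Sitter spacetime. In the flat case the equation of this surface becomes linear in an affine chart.

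## 1. General view on themes and contents

The Gauss equation changes sign with the signature. Convex surfaces have non-negative curvature in Euclidean space, while convex spacelike surfaces have non-positive curvature in the Minkowski space $\mathbb X_0=\mathbb R^{2,1}$.

On the Euclidean side, the theory of complete non-compact surfaces is classical. Every complete metric of non-negative curvature on the plane is realized by a convex surface, and the realizations are classified by data at infinity (Alexandrov, Olovyanishnikov, Pogorelov; see [Po]). Our aim is the Lorentzian counterpart.

### 1.1 Realization

A *Hadamard surface* is an oriented complete CAT(0) space homeomorphic to the plane.

A *convex spacelike surface* is the graph in $\mathbb X_0$ of a convex function $f:\mathbb R^2\to\mathbb R$ whose subgradients lie in the open unit disk $\mathbb D$. It carries the length metric given by $\int\langle\dot c,\dot c\rangle^{1/2}$ on Lipschitz curves.

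A *convex embedding* of $M$ is an orientation preserving isometry onto such a surface.

**Theorem 1.1.** *A metric space is isometric to a complete convex spacelike surface of $\mathbb X_0$ if and only if it is a Hadamard surface. Every smooth, complete, simply connected surface with $K<0$ has a smooth isometric embedding in $\mathbb X_0$.*

Chen and Yin [CY] proved the smooth statement when $K\le-c<0$. Their surfaces are asymptotic to a light cone. This cannot hold in general, because the area of the Gauss image equals the absolute total curvature, which may be finite.

Metrics invariant under a cocompact group were treated by Trapani–Valli [TV] and Labourie–Schlenker [LS] in the smooth case, and by Fillastre–Slutskiy [FS] in the CAT(0) case. To our knowledge the general statement was open.

The difficulty is specifically Lorentzian. A sequence of embeddings can bend infinitely along a geodesic, so that its limit realizes only a part of the metric.

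### 1.2 Classification

The *Gauss map* associates to $q$ the set $N(q)\subset\mathbb H^2$ of future unit normals to the support planes at $q$. We say that it *extends by* $\varphi:\partial M\to\partial\mathbb H^2$ if $q_j\to\eta\in\partial M$ and $\nu_j\in N(q_j)$ imply $\nu_j\to\varphi(\eta)$.

Recall that $M$ is a *visibility* surface if any two ideal points are joined by a geodesic. This holds, for instance, if $M$ is Gromov hyperbolic.

**Theorem 1.2.** *Let $M$ be a visibility Hadamard surface.*

1. *If a convex embedding of $M$ in $\mathbb X_0$ has surjective Gauss map, this map extends by an orientation preserving homeomorphism $\partial M\to\partial\mathbb H^2$.*
2. *Every such homeomorphism arises from exactly one such embedding, up to translation.*
3. *If $M$ is smooth with $K<0$, all these embeddings are smooth.*

**Corollary 1.3.** *Let $S$ be a closed oriented surface of genus $\ge2$ with a locally CAT(0) metric, and let $\rho$ be the holonomy of a hyperbolic structure on $S$. Up to translation, there is exactly one convex embedding of $\tilde S$ in $\mathbb X_0$ that is equivariant under an affine action with linear part $\rho$.*

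The corollary was known for smooth negatively curved metrics [TV] and for polyhedral ones [FP].

### 1.3 The anti de Sitter sector

Regard anti de Sitter space as $\mathbb X_{-1}=SL(2,\mathbb R)$. Right translating the unit normal of a spacelike surface to the identity gives its *left Gauss map*, again with values in $\mathbb H^2$.

**Theorem 1.4.** *Let $M$ be a smooth Hadamard surface with $K<-1$, and let $\varphi:\partial M\to\partial\mathbb H^2$ be an orientation preserving homeomorphism. There is a smooth, future convex, isometric embedding of $M$ in $\mathbb X_{-1}$ whose left Gauss map extends by $\varphi$. It is unique up to right translation.*

Theorems 1.2 and 1.4 belong to the programme of Weyl problems for complete surfaces set out by Schlenker [Sc]. They need neither bounded geometry nor quasisymmetry of $\varphi$.

The cocompact case of Theorem 1.4 is due to Tamburelli [Ta] and Chen–Schlenker [CS]; see also [PS, §1.6]. For constant curvature, both theorems reduce to statements on minimal Lagrangian and landslide extensions [BSc, BSe]. The limiting case $K=-1$ of Theorem 1.4 corresponds to Thurston's earthquake theorem.

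### 1.4 Gauss map and canonical rescaling

Benedetti and Bonsante [BB] encode a spacetime by asymptotic data, read through the Gauss map. They then pass between curvatures by rescaling along the cosmological time. Both steps have parallels in our treatment of surfaces with a prescribed metric.

For existence, we use an intrinsic inequality for the Gauss map, which resembles their separation inequality and holds along geodesics in both sectors. It forces $N(q)$ to be a kind of centre for the boundary values seen from $q$. This excludes infinite bending (Section 3).

For uniqueness, two flat embeddings determine an achronal subset of the static AdS spacetime. The reciprocal of its rescaled cosmological time solves a linear equation and vanishes at infinity (Section 5).

Several tools come from elsewhere.

- Convexity of coordinates along geodesics is a Lorentzian form of Liberman's lemma; compare [BSS].
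- Approximation by right-angled reflection groups appears in [BDMS].
- The mean of two isometric surfaces is a device of Cohn-Vossen and Pogorelov [Po], and our function $\vartheta$ is a non-smooth version of Weingarten's characteristic function.
- The link between pairs of maps to $\mathbb H^2$ and surfaces in $\mathbb X_{-1}$ goes back to Mess and Krasnov–Schlenker; see [BSc, BSe].

## 2. Geometry models

### 2.1 Minkowski and anti de Sitter space

Points of $\mathbb X_0$ are written $(x,t)\in\mathbb R^2\times\mathbb R$, with quadratic form $|x|^2-t^2$. We write $a\preceq b$ if $b-a$ is future causal or zero. Points of $\overline{\mathbb H}^2$ are also represented by vectors $m=(p,1)$ with $|p|\le1$.

A spacelike vector $a$ defines the half-plane
$$H(a)=\{m\in\overline{\mathbb H}^2:\langle m,a\rangle\ge0\}.$$
For spacelike vectors, $a\preceq b$ implies $H(b)\subset H(a)$.

We identify $(x,t)$ with the traceless matrix $x_1E_1+x_2E_2+tE_0$, where
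$$E_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad E_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad E_0=E_2E_1 .$$
Then $ab=\langle a,b\rangle+a\times b$, with $a\times b=\frac12[a,b]$. On horizontal vectors $E_0\times v=Jv$, where $J$ is the rotation by $\pi/2$. The group $PSL(2,\mathbb R)$ acts by $g\cdot a=gag^{-1}$.

The quadratic form $-\det$ extends the scalar product to all matrices and induces the metric of $\mathbb X_{-1}$.

The rotations
$$g=\cos\tau+\sin\tau\;\nu,\qquad \nu\in\mathbb H^2,\quad 0<\tau<\pi, \tag{2.1}$$
form the *static* AdS spacetime, and $\tau$ is its cosmological time. The canonical rescaling of [BB] converts its past part $\{\tau<\pi/2\}$ into the flat future cone, with cosmological time $T=\tan\tau$.

If $\nu$ is represented by $m=(p,1)$, we set
$$\vartheta=\sqrt{1-|p|^2}\,\cot\tau . \tag{2.2}$$
This is the homogeneous form of $1/T$. Since $g$ is a positive multiple of $\vartheta+m$, the pair $(p,\vartheta)$ is an affine chart of projective space.

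We will use the following remark:
$$\text{if } g\to\infty,\text{ then }\vartheta\to0. \tag{2.3}$$
Indeed, $g\to\infty$ means that $\sin\tau/\sqrt{1-|p|^2}\to\infty$.

### 2.2 Hadamard surfaces

A Hadamard surface is proper, and its geodesics extend to complete lines [BH, II.5.12]. Its metric circles are Jordan curves and the geodesic retractions between them are monotone [Th], so $\partial M$ is a circle.

Rays from a point with distinct endpoints are eventually disjoint. Their cyclic order is the one in which they cross a large annulus. We fix a base point $q_0$.

We use two known facts.

**(V)** If $M$ is a visibility surface, $q_j\to\eta$ and $\eta_j\to\eta'\neq\eta$ in $\partial M$, then the rays from $q_j$ to $\eta_j$ meet a fixed ball [BH, II.9.32].

**(A)** The distance of a Hadamard surface is a locally uniform limit of the distances of smooth metrics with $K\le0$, defined on an exhaustion by disks [CHRT]; see also [FS].

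By Gauss–Bonnet, compact geodesic balls in these disks carry polar coordinates $(r,\omega)$. Multiplying the metric by $e^{\delta r^2}$, with $\delta>0$ small, we may assume $K<0$ in (A).

### 2.3 Convex spacelike surfaces

For a map $X$ into $\mathbb X_0$, put $u^m=-\langle X,m\rangle$. A vector $m\in\mathbb H^2$ belongs to $N(q)$ exactly when $u^m$ is minimal at $q$. Denote by $d_f$ the distance on the graph of $f$.

**Lemma 2.1.** *Let $0<L<1$, and let $f_k\to f$ be a locally uniformly convergent sequence of convex $L$-Lipschitz functions.*

1. *The distance $d_f$ is CAT(0). For $m=(p,1)$ with $|p|\le1/L$, the function $u^m$ is convex along its geodesics.*
2. *$d_{f_k}\to d_f$ locally uniformly.*

*Proof.* For a smooth graph, (1) follows from the Gauss equation and the geodesic equation $\ddot c=II(\dot c,\dot c)N$.

Assume that every $f_k$ satisfies (1). By Jensen's inequality, a vertical plane section of a graph is no longer than its chord. So $d_{f_k}$ is bounded by the Minkowski length of the chord. Moreover, the length of a Lipschitz curve is the limit of its chord sums over uniform partitions. Hence $\limsup d_{f_k}\le d_f$.

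Conversely, the $d_{f_k}$-geodesics between two fixed points subconverge uniformly. Three independent linear coordinates are convex along them, so their velocities converge almost everywhere. Their lengths therefore converge to the length of the limit curve. This gives $\liminf d_{f_k}\ge d_f$, and the convergence is locally uniform by equicontinuity.

Taking for $f_k$ the mollifications of $f$ proves (1) for every $f$. The same argument then proves (2). ∎

Near a given point, any convex spacelike surface coincides with the graph of $\inf_y(f(y)+L|x-y|)$ for some $L<1$. So the lemma applies locally.

In particular a complete convex spacelike surface is a Hadamard surface, by the Cartan–Hadamard theorem. This is the easy half of Theorem 1.1.

A convex embedding $X$ also has the following properties.

**(C1)** Along a geodesic, $X$ has one-sided derivatives, and they are non-decreasing for $\preceq$.

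**(C2)** If $u^m$ is affine on a geodesic segment for some $m\in\overline{\mathbb H}^2$, then $X$ is affine on it.

Property (C2) holds because $u^{m'}$ is convex on the segment for all $m'$ near $m$.

### 2.4 The Gauss map along geodesics

Let $X:M\to\mathbb X_\kappa$ be a smooth isometric immersion, with $\kappa\in\{0,-1\}$. Put $\theta=dX$ if $\kappa=0$, and $\theta=dX\,X^{-1}$ if $\kappa=-1$. The (left) Gauss map $N$ is the future unit normal to the image of $\theta$.

In this trivialization the ambient connection is $d+\kappa\,\theta\times$. With the orientation $\theta(Jv)=N\times\theta(v)$ and shape operator $B$, the structure equations are
$$dN=\theta\circ(B+\kappa J),\qquad (\nabla_v\theta)(w)=II(v,w)N-\kappa\,\theta(v)\times\theta(w),\qquad K=\kappa-\det B. \tag{2.4}$$
*Future convex* means $II\ge0$. For a unit vector $v$, let $v^+\in\partial M$ be the endpoint of its ray.

**Definition 2.2.** A Gauss map $N$ is *balanced* for $\varphi$ if the following holds. For every $q$, every $\nu\in N(q)$, and every closed arc $I\subset\partial\mathbb H^2$ of visual angle $3\pi/2$ from $\nu$, there are rays $c,c'$ from $q$ with
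$$d(c(s),c'(s))\ge\sqrt2\,s\quad\text{for all }s\ge0,\qquad \varphi(c(\infty)),\ \varphi(c'(\infty))\in I .$$

**Lemma 2.3.** *Let $X$ be a smooth future convex isometric immersion of a Hadamard surface, whose Gauss map extends by $\varphi$. Then $\varphi(v^+)\in H(\theta(v))$ for every unit vector $v$, and $N$ is balanced for $\varphi$.*

*Proof.* Along the ray $c$ tangent to $v$, (2.4) gives
$$\frac{d}{ds}\theta(\dot c)=II(\dot c,\dot c)\,N. \tag{2.5}$$
Hence $N(c(s))\in H(\theta(\dot c(s)))\subset H(\theta(v))$. Letting $s\to\infty$ gives the first claim.

The two visual half-circles at the ends of $I$ are the ideal arcs of $H(\theta(v))$ and $H(\theta(v'))$, for two orthogonal unit vectors $v,v'$. Their rays diverge at least as fast as in the Euclidean plane. ∎

## 3. From boundary maps towards embeddings

**Theorem 3.1.** *Let either $\kappa=0$ and $M$ be any Hadamard surface, or $\kappa=-1$ and $M$ be a smooth one with $K<-1$. Let $\varphi:\partial M\to\partial\mathbb H^2$ be an orientation preserving homeomorphism.*

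*There is a convex embedding of $M$ in $\mathbb X_\kappa$ whose Gauss map is balanced for $\varphi$. It can be taken smooth if $M$ is smooth with $K<\kappa$. If $M$ is a visibility surface, the Gauss map extends by $\varphi$ and is onto.*

### 3.1 Cocompact models

Our starting point is the following result.

**Theorem 3.2** ([TV] for $\kappa=0$, [Ta] for $\kappa=-1$). *Let $S$ be a closed oriented surface with a smooth metric of curvature $K<\kappa$, and let $\rho$ be the holonomy of a hyperbolic structure on $S$. There is a smooth equivariant future convex isometric embedding $\tilde S\to\mathbb X_\kappa$ whose linear, respectively left, holonomy is $\rho$.*

The Gauss map of this embedding is $\rho$-equivariant. So it is a quasi-isometry, and it extends by the equivariant boundary homeomorphism.

**Proposition 3.3.** *Consider a smooth closed geodesic ball of centre $q_0$ and radius $R+2$, with polar coordinates and $K<\kappa$. Let $\psi$ be an orientation preserving homeomorphism from the circle of directions at $q_0$ onto $\partial\mathbb H^2$, and let $\delta>0$.*

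*The concentric ball of radius $R$ is isometric to a ball in a smooth Hadamard surface $M'$ with the following property. The surface $M'$ has a smooth convex embedding in $\mathbb X_\kappa$ whose Gauss map extends by some $\varphi'$, and $\varphi'(v^+)$ is $\delta$-close to $\psi(v)$ for every direction $v$ at $q_0$.*

*Proof.* We first modify the metric so that it has a standard end. Write it as $dr^2+j^2d\omega^2$, so that $K=-j_{rr}/j$.

Choose a smooth function $h(r)$ that vanishes for $r\le R$, satisfies $h''>h>0$ for $r>R$, and equals $e^{2r}$ for large $r$. For example, take $h'/h=2+w$, where $w\ge0$ equals $(r-R)^{-2}$ near $R$, vanishes for large $r$, and satisfies $w'>-3-w^2$.

Let $\chi(r)\in[0,1]$ equal $1$ for $r\le R+1$ and $0$ for $r\ge R+2$. Replace $j$ by $\chi j+Ch$. For large $C$, the new metric on the plane has $K<\kappa$. With $y=e^{-2r}/2C$, its end is
$$\frac{dy^2+d\omega^2}{4y^2},\qquad \omega\in\mathbb R/2\pi\mathbb Z,\quad y\ \text{small}.$$

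For large $k$, consider the $2k$ semicircles with centres $\omega_i=\pi i/k$ on $\{y=0\}$ and radius $\pi/(k\sqrt2)$. They bound a compact right-angled polygon $P$, which contains the ball of radius $R$ and has constant curvature near its boundary.

Unfolding $P$ across its sides gives a smooth Hadamard surface $M'$ with a cocompact reflection group. Let $D_i$ be the half-plane of $M'$ beyond the $i$-th side. The ray from $q_0$ with direction $\omega_i$ ends in the ideal boundary of $D_i$.

In $\mathbb H^2$, choose small half-planes $D_i'$ around the points $\psi(\omega_i)$, for $i$ even, with disjoint closures. Their boundaries and the common perpendiculars of consecutive ones bound a right-angled $2k$-gon $P'$. A side preserving homeomorphism $P\to P'$ extends equivariantly to $M'\to\mathbb H^2$, and sends $D_i$ to $D_i'$ for $i$ even.

Apply Theorem 3.2 to a torsion free, orientation preserving subgroup of finite index. The resulting map $\varphi'$ sends the ideal boundary of $D_i$ to that of $D_i'$.

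The maps $v\mapsto\varphi'(v^+)$ and $\psi$ are monotone, and they are close at every even $\omega_i$. So they are $\delta$-close when $k$ is large and the $D_i'$ are small. ∎

### 3.2 Approximation of the boundary map

Let $(M,\varphi)$ be as in Theorem 3.1. If $M$ is smooth with $K<\kappa$, we use its own metric. Otherwise we use the metrics given by (A).

Applying Proposition 3.3 with $R=n$, $\delta=1/n$ and maps $\psi_n$ gives surfaces $M_n$ and maps $X_n,N_n,\varphi_n$. Larger and larger balls of $M_n$ are identified with subsets of $M$, so locally uniform convergence of rays makes sense.

**Lemma 3.4.** *The maps $\psi_n$ can be chosen so that, whenever rays $c_n$ of $M_n$ converge to a ray $c$ of $M$,*
$$\varphi_n(c_n(\infty))\to\varphi(c(\infty)).$$

*Proof.* The distance between asymptotic rays is non-increasing, so it is enough to treat rays from $q_0$.

Let $F\subset\partial M$ be countable and dense. For each $\eta\in F$, choose directions $v_{n,\eta}$ at $q_0$ whose geodesics converge to the ray from $q_0$ to $\eta$.

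Three rays converging to rays with distinct endpoints eventually have the cyclic order of their limits, since this order is read in a fixed annulus. So we can choose $\psi_n$ with $\psi_n(v_{n,\eta})=\varphi(\eta)$ for all $n\ge n(\eta)$.

Suppose that $c(\infty)$ lies strictly between $\eta_1,\eta_2\in F$. Then $\dot c_n(0)$ eventually lies between $v_{n,\eta_1}$ and $v_{n,\eta_2}$. The conclusion follows from the continuity of $\varphi$. ∎

### 3.3 Convergence

**Lemma 3.5.** *The Gauss maps $N_n$ are uniformly bounded on every compact subset of $M$.*

*Proof.* Otherwise, after extraction, $q_n\to q$ in $M$ and $N_n(q_n)\to\xi\in\partial\mathbb H^2$. Let $I_n$ be the arc of visual angle $3\pi/2$ from $N_n(q_n)$ that faces away from a fixed point of $\mathbb H^2$. These arcs shrink to $\xi$.

The two rays given by Lemma 2.3 subconverge to rays $c,c'$ of $M$ with $d(c(s),c'(s))\ge\sqrt2s$. Their endpoints are distinct. By Lemma 3.4, $\varphi$ sends both endpoints to $\xi$, which contradicts its injectivity. ∎

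*Proof of Theorem 3.1.* **The flat limit.** Normalize $X_n(q_0)=0$. By Lemma 3.5 the maps $X_n$ are locally uniformly Lipschitz, so a subsequence converges to a map $X$.

The horizontal projection of $X_n$ does not decrease lengths. Hence $X_n(M_n)$ is the graph of an entire convex function $f_n$, and this projection does not decrease distances. The horizontal projection of $X$ is therefore injective and proper, so it is a homeomorphism onto $\mathbb R^2$.

It follows that $f_n$ converges to a convex function $f$, with gradients locally uniformly bounded away from $\partial\mathbb D$. By Lemma 2.1, $X$ is a local isometry onto the graph of $f$. A bijective local isometry of length spaces is an isometry.

Every pair $(q,\nu)$ with $\nu\in N(q)$ is a limit of pairs $(q_n,N_n(q_n))$, by convergence of subdifferentials. So Lemmas 2.3 and 3.4 show that $N$ is balanced for $\varphi$.

**Regularity.** Suppose that $M$ is smooth with $K<0$. On any fixed disk, for large $n$,
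$$\det D^2f_n=-K\,(1-|Df_n|^2)^2 .$$
Here $K$ is read in the graph coordinates, in which it is uniformly Lipschitz. The right-hand side lies between two positive constants independent of $n$.

In dimension two, bounded convex functions with such determinant bounds are uniformly strictly convex and satisfy interior $C^{1,\alpha}$ estimates. If the determinant is bounded in $C^\alpha$, they satisfy interior $C^{2,\alpha}$ estimates (Alexandrov, Heinz, Caffarelli; see [Fi]).

Thus the second fundamental forms are locally bounded in $C^\alpha$. Equation (2.4) and the Schauder estimates now bound all derivatives of $X_n$, so the convergence is smooth.

**The AdS limit.** Normalize $X_n(q_0)=1$ by a right translation, which does not change $N_n$. Since $dX_n=\theta_nX_n$, Lemma 3.5 again gives local Lipschitz bounds and uniformly spacelike tangent planes.

In an affine chart centred at $X_n(q)$, a ball of fixed radius about $q$ is then a convex graph. It satisfies
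$$\det D^2f_n=(-1-K)\,\Psi(x,f_n,Df_n),$$
with $\Psi$ smooth and positive. The same estimates give a smooth limit, which is balanced for $\varphi$. It is an embedding by Lemma 6.1 below.

**Boundary values.** Let $M$ be a visibility surface. Suppose that $q_j\to\eta$, while $\nu_j\in N(q_j)$ converges to a point of $\overline{\mathbb H}^2$ other than $\varphi(\eta)$.

Some open arc $U\ni\varphi(\eta)$ then has visual angle at most $\pi/2$ from all the $\nu_j$. By the balancing property, there are rays $c_j,c_j'$ from $q_j$, with endpoints outside $\varphi^{-1}(U)$, such that $d(c_j(s),c_j'(s))\ge\sqrt2s$.

By (V), after extraction, all these rays meet a fixed ball $B(q_0,r)$. At time $s_j=d(q_0,q_j)$ the two rays are therefore at distance at most $4r$. This is impossible, since $s_j\to\infty$. So $N$ extends by $\varphi$.

In the smooth case, $N$ is onto by a degree argument. In the general flat case, the domain of the Legendre transform $f^*$ is convex and its closure contains $\partial\mathbb D$. It therefore contains $\mathbb D$, which means that $N$ is onto. ∎

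Theorem 1.1 is now proved.

## 4. From embeddings towards boundary maps

For $q\ne q_0$, let $t(q)$ be the final velocity of $X$ along the geodesic from $q_0$ to $q$.

**Proposition 4.1.** *Let $X$ be a convex embedding of a Hadamard surface in $\mathbb X_0$ with surjective Gauss map.*

1. *The functions $u^m$ are proper, locally uniformly in $m\in\mathbb H^2$. As $q\to\infty$, the half-plane $H(t(q))$ leaves every compact subset of $\mathbb H^2$.*
2. *The Gauss map extends by a continuous map $\varphi$ of degree one. The function $u^{\varphi(\eta)}$ is strictly decreasing along every ray ending at $\eta$.*
3. *If $M$ is a visibility surface, then $\varphi$ is a homeomorphism.*

*Proof.* (1) Surjectivity means that $f^*$ is finite on $\mathbb D$, and this gives the properness. If $u^m(q)>u^m(q_0)$, then the final slope $-\langle t(q),m\rangle$ is positive by convexity. So $m\notin H(t(q))$.

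(2) For a ray $c$, put $\Delta(s)=X(c(s+1))-X(c(s))$. By (C1), and by (1) with base point $c(0)$, the half-planes $H(\Delta(s))$ decrease to a point $\xi\in\partial\mathbb H^2$.

Let $q_j\to c(\infty)$ and $\nu_j\in N(q_j)$. The function $u^{\nu_j}$ is non-increasing along the segment $[c(0),q_j]$, and these segments converge to $c$. So every accumulation point of $(\nu_j)$ lies in every $H(\Delta(s))$, that is, $\nu_j\to\xi$. This defines $\varphi$ and proves its continuity.

Since $\xi\in H(\Delta(s))$ for all $s$, the convex function $u^\xi\circ c$ is non-increasing. If it were constant on an interval, it would be eventually constant. By (C2), $\Delta(s)$ would be eventually constant too, which is impossible.

To compute the degree, apply an isometry so that $X(q_0)=0$ and $f\ge0$. Let $c$ be the ray from $q_0$ to $\eta$, and write $X(c(1))=(x,t)$ and $\varphi(\eta)=(p,1)$. Then $p\cdot x>t\ge0$. As $\eta$ goes around $\partial M$, the point $x$ winds once around the origin, and so does $p$.

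(3) Suppose that two distinct ideal points have the same image $\xi$. Then $u^\xi$ decreases strictly in both directions along a line joining them, which is absurd. ∎

## 5. Flat vs AdS Lorentzian geometry

**Theorem 5.1.** *Let $X_1,X_2$ be convex embeddings of a Hadamard surface in $\mathbb X_0$. Suppose that their Gauss maps are surjective and extend by the same homeomorphism $\varphi$. Then $X_1-X_2$ is constant.*

Together with Theorem 3.1 and Proposition 4.1, this gives Theorem 1.2.

Throughout the section we put
$$X=\tfrac12(X_1+X_2),\qquad W=\tfrac12(X_1-X_2)=(w,\zeta).$$
We first show that $X$ parametrizes a convex surface. We then construct a function $\vartheta$ on its Gauss image, and finally study the equation that $\vartheta$ satisfies.

### 5.1 The mean surface

**Lemma 5.2.** *The map $X$ is a locally bi-Lipschitz parametrization of a convex spacelike surface with surjective Gauss map.*

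*Proof.* Let $q\neq q'$ lie in a compact set of diameter $D$. Extend their segment to a line $c$, with $c(0)=q$ and $c(d)=q'$, and let $\xi=\varphi(c(+\infty))$. By convexity,
$$u_i^\xi(q)-u_i^\xi(q')\ \ge\ d\,\big(u_i^\xi(c(D))-u_i^\xi(c(D+1))\big)\ \ge\ \epsilon\,d .$$
The constant $\epsilon>0$ depends only on the compact set. Indeed the bracket is positive by Proposition 4.1, and it is continuous on a compact family of lines.

The symmetric inequality holds for the other end of $c$. Write $X(q')-X(q)=(\Delta x,\Delta t)$ and average over $i$. The two inequalities give
$$|\Delta x|\ge|\Delta t|+\epsilon\,d(q,q').$$

So the horizontal projection of $X$ is injective and locally bi-Lipschitz. It is also proper, because the time coordinate of $X$ is proper and $|\Delta t|\le|\Delta x|$. Hence $X(M)$ is the graph of an entire function $f$, which is locally Lipschitz with constant less than $1$.

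Suppose that $f$ is differentiable at the projection of $X(q)$, and let $m$ be the normal there. The convex function $u_1^m+u_2^m$ on $M$ is stationary at $q$, so it is minimal at $q$. Thus the graph lies above its tangent plane at a dense set of points, and $f$ is convex.

For every $m\in\mathbb H^2$ the function $u_1^m+u_2^m$ is proper, so it attains a minimum. Hence the Gauss map is onto. ∎

From now on $f$ and $N$ refer to the mean surface.

### 5.2 The comparison surface

Call $q$ *admissible* if there is a curve $c:(-\delta,\delta)\to M$, with $c(0)=q$, such that both derivatives $e_i=(X_i\circ c)'(0)$ exist and are non-zero.

**Lemma 5.3.** *Let $q$ be admissible and $m\in N(q)$. There is a non-trivial rotation $g$ about $m$ with $e_1+g\cdot e_2=0$. If $a_1,a_2$ are the initial velocities of $X_1,X_2$ along any geodesic from $q$, then*
$$a_1+g\cdot a_2\succeq0. \tag{5.1}$$
*Consequently, for all $q'\in M$,*
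$$X_1(q')-X_1(q)+g\cdot\big(X_2(q')-X_2(q)\big)\succeq0. \tag{5.2}$$

*Proof.* The tangent cone of $X_i(M)$ at $q$ is a convex surface containing the line $\mathbb Re_i$. So it is a union of two half-planes $\mathbb Re_i+\mathbb R_{\ge0}b_i^\pm$. Here $b_i^\pm$ are unit spacelike vectors orthogonal to $e_i$, on its left and on its right.

The blow-ups of $X_1\circ X_2^{-1}$ at $X_2(q)$ are uniformly bi-Lipschitz. By Lemma 2.1, a subsequence converges to an orientation preserving isometry between the two cones. This isometry sends $se_2$ to $se_1$ for all real $s$, and it sends $a_2$ to $a_1$.

Thus $e_1$ and $e_2$ have the same length, which we normalize to $1$. Moreover
$$a_i=\alpha e_i+\beta b_i,\qquad \beta\ge0,$$
with the same $\alpha$, the same $\beta$, and the same side $b_i=b_i^\pm$ for $i=1,2$.

Since $m$ is a support normal, $\langle e_1+e_2,m\rangle=0$. So there is a unique rotation $g$ about $m$ sending $e_2$ to $-e_1$. It is non-trivial because $e_1+e_2\neq0$, by Lemma 5.2.

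The unit spacelike vectors $b_1$ and $-g\cdot b_2$ belong to the Lorentzian plane $e_1^\perp$. They lie on the same branch of its unit hyperbola, because
$$\det(e_1,-g\cdot b_2,m)=\det(e_2,b_2,m).$$
Their difference is therefore timelike or zero, and so is $a_1+g\cdot a_2=\beta(b_1+g\cdot b_2)$.

The product of this vector with $m$ is $\langle a_1+a_2,m\rangle\le0$. This proves (5.1), and (5.2) follows by (C1). ∎

Let $\mathcal E\subset\mathbb D$ be the set of $p$ such that $m=(p,1)$ is a normal at some admissible point.

**Proposition 5.4.** *The rotation $g$ depends only on $p\in\mathcal E$. The function $\vartheta$ defined from it by (2.2) extends to a locally Lipschitz function on $\mathbb D$ that tends to $0$ at $\partial\mathbb D$.*

*Proof.* **Achronality.** Take two triples $(q,m,g)$ and $(q',m',g')$ as in Lemma 5.3, and put $h=g'^{-1}g$. We claim that $h\cdot a\succeq a$ for some spacelike vector $a$.

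If $q\ne q'$, add the two inequalities (5.2) and take $a=X_2(q')-X_2(q)$. If $q=q'$, differentiate (5.2) for $g'$, in both directions, along the curve that defines $g$. This gives $e_1+g'\cdot e_2=0$, so we can take $a=e_2$.

It follows that $h$ is not a non-trivial rotation. Otherwise $h\cdot a-a$ would be causal and orthogonal to the timelike axis of $h$, hence zero. But a non-trivial rotation fixes no spacelike vector.

In the notation of (2.1),
$$\tfrac12\operatorname{tr}h=\cos(\tau-\tau')+\sin\tau\sin\tau'\,\big(\cosh d(\nu,\nu')-1\big).$$
This number is larger than $-1$, so it must be at least $1$. Therefore
$$\sin\frac{|\tau-\tau'|}{2}\le\sinh\frac{d(\nu,\nu')}{2}. \tag{5.3}$$
In particular $g$ is determined by $p$.

**Local bounds.** If $p$ stays in a compact subset of $\mathbb D$, then $q$ stays in a compact subset of $M$, by Proposition 4.1(1). The unit vectors $e_i$ are then bounded, and $e_1+e_2$ is bounded away from zero by Lemma 5.2. So $\tau$ stays away from $0$ and $\pi$. By (5.3), $\vartheta$ is Lipschitz on the intersection of $\mathcal E$ with any compact subset of $\mathbb D$.

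**Behaviour at infinity.** If $|p|\to1$, then $q\to\infty$. Apply (5.1) to the geodesic from $q$ back to $q_0$. For a fixed $o\in\mathbb H^2$, this gives
$$\langle t_1(q),o\rangle+\langle t_2(q),g^{-1}\cdot o\rangle\ge0 .$$
By Proposition 4.1(1), the first term is eventually negative. So $g^{-1}\cdot o\in H(t_2(q))$, and the same proposition shows that $g\to\infty$. By (2.3), $\vartheta\to0$.

Finally, cover $\mathbb D$ by a central disk and a locally finite family of concentric annuli. On each of them, extend $\vartheta$ to a Lipschitz function with the same supremum norm. Glue these extensions by a partition of unity. ∎

### 5.3 The rescaled equation

The graph $\{(x,p):p\in\partial f(x)\}$ has Minty's parametrization by $z=x+p\in\mathbb R^2$. It plays here the role that the level surface of the cosmological time plays in [BB].

The maps $x(z)$ and $p(z)$ are $1$-Lipschitz gradients of convex functions. So almost everywhere
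$$Dp=A,\qquad Dx=1-A,\qquad A=A^{T},\qquad 0\le A\le1 .$$
The map $p:\mathbb R^2\to\mathbb D$ is onto and proper. We regard $X_1$, $X_2$ and $\vartheta$ as locally Lipschitz functions of $z$.

**Lemma 5.5.** *Almost everywhere on $\mathbb R^2$,*
$$dw=p\,d\zeta-\vartheta\,J\,dx. \tag{5.4}$$

*Proof.* Fix a point of differentiability and a direction. If $dX$ vanishes in that direction, so does $dW$, by Lemma 5.2, and there is nothing to prove.

Otherwise the corresponding point of $M$ is admissible. The relation $e_1+g\cdot e_2=0$ reads
$$e_1(\vartheta+m)+(\vartheta+m)e_2=0 .$$
Its traceless part is $\vartheta\,dX=m\times dW$. The horizontal part of this identity is $\vartheta\,dx=J(dw-p\,d\zeta)$, which is (5.4). ∎

**Lemma 5.6.** *Almost everywhere, $\vartheta\,dx=0$.*

*Proof.* For locally Lipschitz functions, $d(h\,dk)=dh\wedge dk$ as distributions. So (5.4) implies
$$dp_j\wedge d\zeta=d\vartheta\wedge(Jdx)_j,\qquad j=1,2. \tag{5.5}$$

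Since $\vartheta$ is a locally Lipschitz function of $p$, its differential in $z$ vanishes on $\ker A$. So $\nabla\vartheta=Ay$ for a measurable vector field $y$, where all gradients are taken in $z$.

Put $S=A\operatorname{adj}(1-A)$. If $\lambda_1,\lambda_2$ are the eigenvalues of $A$, then $S$ is symmetric, with non-negative eigenvalues
$$\lambda_1(1-\lambda_2),\qquad \lambda_2(1-\lambda_1).$$
Using $\operatorname{adj}P=-JPJ$ for symmetric $P$, equation (5.5) becomes $AJ\nabla\zeta=Sy$.

Let $\ell=\ell_0+b\cdot p$ be an affine function of $p$, and put $\zeta_b=b\cdot Jx$. Then $\nabla\ell=Ab$ and $AJ\nabla\zeta_b=Sb$. Subtract, and take the scalar product with $y-b$:
$$\nabla(\vartheta-\ell)\cdot J\nabla(\zeta-\zeta_b)=(y-b)\cdot S(y-b). \tag{5.6}$$

Suppose that $\vartheta(p_0)=4\delta>0$. Take $\ell_0=2\delta$ and $|b|<\delta$. By Proposition 5.4, the function $(\vartheta-\ell)_+$ is Lipschitz with compact support in $\mathbb R^2$. The left side of (5.6) is a Jacobian, so its integral over $\{\vartheta>\ell\}$ is zero.

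Hence $S(y-b)=0$ almost everywhere on $\{\vartheta>3\delta\}$. Three affinely independent choices of $b$ give $S=0$ there. Negative values of $\vartheta$ are treated in the same way.

On the open set $\{\vartheta\ne0\}$ we therefore have $\lambda_1=\lambda_2\in\{0,1\}$ almost everywhere. So $p(z)$ satisfies the Cauchy–Riemann equations there, and is holomorphic by Weyl's lemma. On each component, either $A\equiv0$ or $A\equiv1$.

If $A\equiv0$ on a component, then $p$ and $\vartheta$ are constant on its closure. The component is then closed, so it is the whole plane. This contradicts the surjectivity of $p$. So $A\equiv1$, that is, $dx=0$. ∎

*Proof of Theorem 5.1.* By the last two lemmas, $dw=p\,d\zeta$. Differentiating gives $dp_j\wedge d\zeta=0$, and hence $dp_j\wedge dW=0$. For every test function $\psi$ on $\mathbb D$, Stokes' formula then gives
$$\int_{\mathbb R^2}W\,d(\psi\circ p)\wedge dp_j=0,\qquad j=1,2 .$$

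The map $z\mapsto p$ has non-negative Jacobian. It has exactly one preimage over each point where $f^*$ is differentiable. Regard $W$ as a continuous function of $x$. By the area formula, $W\circ\nabla f^*$ has zero distributional derivative on $\mathbb D$.

So $W\circ\nabla f^*$ equals a constant $W_0$ almost everywhere. It equals $W_0$ wherever it is defined, because $\nabla f^*$ is continuous on its domain [Ro, 25.5].

Every $x$ belongs to some face $\partial f^*(p)$. Such a face is the convex hull of limits of gradients of $f^*$ [Ro, 25.6], and $W=W_0$ at these limits. It remains to check that $W$ is affine along the segments of the face.

Two points of the face correspond to two minima of $u_1^m+u_2^m$ in $M$. Both summands are convex, so both are affine along the geodesic joining these minima. By (C2), $X_1$ and $X_2$ are affine along this geodesic, and hence so are $X$ and $W$. Therefore $W\equiv W_0$. ∎

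### 5.4 Equivariant theory

Let a group $\Gamma$ act on a visibility Hadamard surface by orientation preserving isometries. Suppose that $\varphi$ is equivariant under a representation $\rho:\Gamma\to PSL(2,\mathbb R)$, and let $X$ be the corresponding embedding.

For $\gamma\in\Gamma$, the embeddings $X\circ\gamma$ and $\rho(\gamma)\cdot X$ have the same boundary map. By Theorem 5.1 they differ by a translation. So $X$ is equivariant under an affine action with linear part $\rho$.

**Cocompact case.** In the setting of Corollary 1.3, $\tilde S$ is Gromov hyperbolic, and there is exactly one $\rho$-equivariant homeomorphism $\varphi$. This gives existence.

The Gauss image of any equivariant convex embedding is $\rho$-invariant, so it accumulates on all of $\partial\mathbb H^2$. As in Section 3.3, the Gauss map is then onto. Its boundary map is equivariant, so it equals $\varphi$. Corollary 1.3 follows.

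## 6. Uniqueness in anti de Sitter space

The existence part of Theorem 1.4 is contained in Theorem 3.1. For uniqueness we use the comparison surface again. It is now smooth, but its properness needs a different argument, because the half-planes in (2.5) need not shrink to a point.

### 6.1 Asymptotic behaviour

Let $X:M\to\mathbb X_{-1}$ be a smooth future convex isometric immersion of a Hadamard surface with $K<-1$. Denote by $\mathcal N=NX$ its unit normal in the space of matrices.

**Lemma 6.1.** *The map $X$ is a proper embedding. Any two elements of $X(M)\cup\mathcal N(M)$ have non-positive scalar product.*

*Proof.* Fix $q$, and put $h=-\langle X,\mathcal N(q)\rangle$ and $k=-\langle\mathcal N,\mathcal N(q)\rangle$. With $I$ the metric of $M$,
$$\nabla^2h=h\,I+k\,II,\qquad \nabla k=B\nabla h .$$
At $q$ we have $h=0$, $dh=0$ and $k=1$. So $h\ge0$ and $k>0$ on a small closed ball centred at $q$.

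On any closed ball centred at $q$ with these two properties, $h$ is strictly convex. Its descending gradient lines stay in the ball and converge to $q$, and $k$ decreases along them. Hence $k\ge1$ on the ball, and $h>0$ away from $q$. By continuation in the radius, these inequalities hold on all of $M$.

Since $q$ is arbitrary, we also have $\langle\mathcal N,X(q)\rangle\le0$. So the function $-\langle X,X(q)\rangle$ satisfies $u''\ge u$ along geodesics, and it is at least $\cosh d(q,\cdot)$. This proves the remaining claims. ∎

Now assume that $N$ extends by a homeomorphism $\varphi$, so that $N$ is onto. The point $\varphi(\eta)$ is represented by a nilpotent matrix $\xi$. Let $L_\eta\subset\mathbb R^2$ be its kernel, which is also its image.

**Lemma 6.2.** *Let $c$ be a ray ending at $\eta$. If $\theta(\dot c(s))$ converges to $a$, then $a$ acts as the identity on $L_\eta$.*

*Proof.* Let $Z$ be a limit point of $X(c(s))/\|X(c(s))\|$. It has rank one, so we can write $Z=v\otimes\lambda_0$.

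The matrix $a$ has eigenvalues $\pm1$, and $\dot X=\theta(\dot c)X$ along $c$. Every narrow cone around the $+1$ eigenline of $a$ is eventually invariant under this linear equation. Hence $av=v$, and it suffices to show that $v\in L_\eta$.

Suppose not. Then $v'=\xi v$ is independent of $v$, and $\xi Z=v'\otimes\lambda_0$ is a limit of positive multiples of $\mathcal N(c(s))$. Take any $q\in M$ and put $\lambda=\lambda_0X(q)^{-1}$. Lemma 6.1 gives
$$\lambda(v)\ge0,\qquad \lambda(v')\ge0,\qquad \lambda(N(q)v)\le0,\qquad \lambda(N(q)v')\le0 .$$

The matrix $N(q)$ is a complex structure on $\mathbb R^2$. These inequalities say that $v$ and $v'$ form an angle at most $\pi/2$ with respect to it. Since $N$ is onto, this holds for every conformal structure on $\mathbb R^2$, which is impossible for two independent vectors. ∎

### 6.2 The comparison surface

*End of the proof of Theorem 1.4.* Let $X_1,X_2$ be two embeddings with the same boundary map $\varphi$. Define a smooth map $g:M\to PSL(2,\mathbb R)$ by
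$$\theta_1+g\cdot\theta_2=0,\qquad g\cdot N_2=N_1 .$$

**The map $g$ takes values in the static spacetime.** Since $II>0$, Lemma 2.3 and (2.5) give $\langle\varphi(v^+),\theta_i(v)\rangle>0$ for $i=1,2$. So $g(q)$ cannot fix $\varphi(v^+)$. These points fill $\partial\mathbb H^2$, so $g(q)$ is a non-trivial rotation.

**The map $g$ is proper.** Suppose that $q_n\to\eta$ and $g(q_n)\to g_\infty$. Since $g\cdot N_2=N_1$, the element $g_\infty$ preserves $L_\eta$.

Let $t_i(q_n)$ be the value of $\theta_i$ on the final velocity of $[q_0,q_n]$. By (2.5) these vectors are bounded below for $\preceq$. The relation $t_1=-g\cdot t_2$ bounds them above. So we may assume that they converge, to limits $t_i^\infty$.

Let $c$ be the ray from $q_0$ to $\eta$. Then $\theta_i(\dot c(s))\preceq t_i^\infty$ for all $s$. Thus $\theta_i(\dot c(s))$ increases to a limit $a_i\preceq t_i^\infty$.

Both $a_i$ and $t_i^\infty$ are orthogonal to $\xi=\varphi(\eta)$. Their difference is causal or zero, so it is a multiple of $\xi$. By Lemma 6.2, each $t_i^\infty$ acts as the identity on $L_\eta$. This contradicts $t_1^\infty=-g_\infty t_2^\infty g_\infty^{-1}$.

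**The map $g$ is a saddle immersion.** Fix a local orthonormal frame $(e_1,e_2)$ of $M$. Choose $F_i\in SL(2,\mathbb R)$ sending $(E_1,E_2,E_0)$ to $(\theta_ie_1,\theta_ie_2,N_i)$.

By (2.4), $F_i^{-1}dF_i=\omega E_0+\beta_i$. The connection term $\omega$ is the same for $i=1,2$. The form $\beta_i$ is horizontal, and $2\beta_iE_0$ represents $B_i-J$.

Then $g=F_1E_0F_2^{-1}$ has unit normal $g^\perp=F_1F_2^{-1}$, and
$$dg=F_1(\beta_1+\beta_2)E_0F_2^{-1},\qquad dg^\perp=F_1(\beta_1-\beta_2)F_2^{-1}.$$
So $g$ is a spacelike immersion, and the determinant of its shape operator is
$$\frac{\det(B_1-B_2)}{\det(B_1+B_2)+4}\le0 .$$
The sign holds because $B_1$ and $B_2$ are positive definite with equal determinants.

**Conclusion.** Use the affine chart $(p,\vartheta)$. By properness and (2.3), $\vartheta\to0$ at infinity in $M$.

Suppose that $\vartheta$ is positive somewhere. For small $\delta>0$, the function $\vartheta+\delta|p|^2$ then attains a maximum on $M$. At that point $g$ touches a paraboloid from its convex side, so its second fundamental form is definite. Definiteness is projectively invariant, so this is a contradiction. Negative values are excluded in the same way.

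Thus $g$ lies in the plane of traceless matrices, whose unit normal is the identity. So $g^\perp=\pm1$, which means that $\theta_1=\theta_2$. Therefore $X_2^{-1}X_1$ is constant. ∎

## 7. Complements

We list three questions that the arguments above leave open.

**(1) Non-surjective Gauss maps.** Theorem 1.1 applies to all Hadamard surfaces, whereas Theorem 1.2 concerns visibility surfaces and surjective Gauss maps. A classification of the remaining embeddings should involve boundary maps onto the frontier of a convex subset of $\mathbb H^2$.

**(2) Singular metrics in the AdS sector.** Does Theorem 1.4 hold for every CAT($-1$) plane? The argument of Section 5 uses the additive structure of $\mathbb X_0$.

**(3) Zeros of the curvature.** For a smooth metric with $K\le0$ we obtain a convex isometric embedding. We do not know whether it can be chosen smooth at the zeros of $K$.
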